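\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}

\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\bbR{{\mathbb R}}
\def\bbD{{\mathbb D}}
\def\bbT{{\mathbb T}}
\def\bbZ{{\mathbb Z}}
\def\calS{{\mathcal S}}
\def\calA{{\mathcal A}}
\def\calC{{\mathcal C}}
\def\calK{{\mathcal K}}
\def\calJ{{\mathcal J}}
\def\calX{{\mathcal X}}
\def\eps{\epsilon}
\def\tx{\tilde x}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arsinh}{arsinh}

\title[Euler Equations on Rough Planar Domains]{Uniqueness and Non-uniqueness for the Euler Equations on Rough Planar Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

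\begin{abstract}
We prove that on every bounded convex planar domain, each bounded initial vorticity of one sign gives rise to a unique global weak solution to the Euler equations. The vorticity need not be constant near any part of the boundary. The same holds whenever the tangent angle of the boundary, in the conformal parametrization, is the sum of an increasing function and a $\frac12$-H\"older function, and on $C^{1,1/2}$ domains no sign condition is needed. The exponent $\frac12$ is sharp in both results. For each $\alpha<\frac12$ we construct a $C^{1,\alpha}$ domain, smooth except at one point, on which the unforced Euler equations have two different solutions with bounded positive vorticity and the same initial data. Yudovich's theorem therefore holds on all bounded simply connected $C^{1,\alpha}$ domains precisely when $\alpha\ge\frac12$.
\end{abstract}

\maketitle

\section{Introduction}

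The velocity $u$ of an ideal fluid in a bounded simply connected domain $\Omega\subseteq\bbR^2$ is divergence-free, is tangent to $\partial\Omega$, and satisfies the Euler equations $\partial_tu+(u\cdot\nabla)u=-\nabla P$. In terms of the vorticity $\omega:=\partial_1u_2-\partial_2u_1$, these read
\beq\label{1.1}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi,\qquad \psi=\Delta^{-1}\omega,
\eeq
where $\nabla^\perp:=(-\partial_2,\partial_1)$ and $\Delta$ carries the Dirichlet boundary condition. When $\partial\Omega$ is smooth, Yudovich's theorem \cite{Yud} says that a bounded initial vorticity determines exactly one solution with bounded vorticity. This paper asks how rough $\partial\Omega$ can be before that statement fails.

\medskip
\noindent{\bf Earlier Existence and Uniqueness Results}
\medskip

Existence is not at issue: G\'erard-Varet and Lacave \cite{GL} proved it without any regularity of $\partial\Omega$. The classical uniqueness proofs, on the other hand, need an almost Lipschitz velocity. They were extended to piecewise smooth domains with angles at most $\frac\pi2$ in \cite{BDT,LMW,DT}, but they break down at a single obtuse corner.

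One way around this is to assume that the vorticity is initially constant near $\partial\Omega$, and to show that it stays so. Following work of Lacave \cite{Lac} and of Lacave and Zlato\v s \cite{LZ} on domains with corners, Han and Zlato\v s \cite{HZ1} did this on a large class of domains that contains all convex and all $C^{1,\alpha}$ ones. In \cite{HZ2} they also allowed angles greater than $\pi$ for non-negative solutions, still constant near $\partial\Omega$. Removing the constancy hypothesis is singled out in \cite{HZ1} as the main remaining difficulty.

The strongest results in that direction are due to Agrawal and Nahmod. In \cite{AN1} they treated an obtuse sector and non-negative vorticities supported on one side of its bisector. In \cite{AN2} they proved uniqueness for all bounded vorticities when the Riemann mapping is bi-Lipschitz, has boundary values in $H^{3/2}$, and satisfies one further condition. This covers $C^{1,\alpha}$ domains with $\alpha>\frac12$ and convex $C^{1,\alpha}$ domains with $\alpha>0$. It excludes all corners, and it leaves open general $C^{1,\alpha}$ domains with $\alpha\le\frac12$.

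Non-uniqueness with $L^p$ vorticity was obtained by Vishik \cite{Vis} in the presence of a force, and without one in the recent preprints \cite{Choi,Coi,HQSZ}. The vorticity is unbounded in all these examples. We know of no earlier example of non-uniqueness for \eqref{1.1} with bounded vorticity on a bounded domain.

\medskip
\noindent{\bf Definitions and Main Results}
\medskip

We remove the constancy hypothesis from the uniqueness theorem of \cite{HZ1} for vorticities of one sign on a class of domains that includes all convex ones. We also show that it cannot be removed on all the domains considered there, and we find the exact H\"older threshold between these two behaviors.

A {\it solution} with initial condition $\omega_0\in L^\infty(\Omega)$ will always be a global weak solution from the Yudovich class. That is, $\omega\in L^\infty((0,\infty)\times\Omega)$, $u=\nabla^\perp\Delta^{-1}\omega$, and
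\[
\int_0^\infty\!\!\int_\Omega\omega\,(\partial_t\varphi+u\cdot\nabla\varphi)\,dp\,dt=-\int_\Omega\omega_0\,\varphi(0,\cdot)\,dp\qquad\forall\varphi\in C_0^\infty([0,\infty)\times\Omega).
\]
We write $X_t^p$ for the trajectory of $u$ that starts at $p\in\Omega$.

Let $\Omega$ be a bounded Lipschitz domain whose boundary is a Jordan curve. Let $\calS:\bbD\to\Omega$ be a conformal bijection from the unit disc, and put $J:=|\calS'|^2$. As in \cite{HZ1}, we assume that $\Omega$ is {\it regulated}: the counter-clockwise forward tangent exists at each point $\calS(e^{is})$, and its argument $\bar\beta(s)$ has one-sided limits everywhere. The branch of $\bar\beta$ is chosen so that its jump at a corner is $\pi$ minus the interior angle. We will use the following case of \cite[Theorem 1.1]{HZ1}.

\begin{thmA}[Han--Zlato\v s]
Assume that $\bar\beta$ is the sum of a non-decreasing function and a Dini continuous function, both with $2\pi$-periodic derivatives. Then for any solution, $u$ is continuous on $[0,\infty)\times\Omega$, the map $p\mapsto X_t^p$ takes $\Omega$ onto $\Omega$ for all $t\ge0$, and $\omega(t,X_t^p)=\omega_0(p)$ almost everywhere. If $\omega_0$ is constant near $\partial\Omega$, then the solution is unique.
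\end{thmA}

Since $u$ is divergence-free and locally log-Lipschitz, these maps are measure preserving homeomorphisms, and $\omega\in C([0,\infty);L^1(\Omega))$. Our hypothesis on the domain is the following.

\begin{itemize}
\item[{\bf(G)}] $\Omega$ is as above and $\bar\beta=\beta_1-\beta_2+\beta_3$, where the three functions have $2\pi$-periodic distributional derivatives, $\beta_1$ is non-decreasing, $\beta_2$ is non-decreasing and Dini continuous, and $\beta_3$ is locally $\frac12$-H\"older continuous.
\end{itemize}

Every bounded convex domain satisfies {\bf(G)} with $\beta_2=\beta_3=0$. Every $C^{1,1/2}$ domain satisfies it with $\beta_1=\beta_2=0$, by the Kellogg--Warschawski theorem \cite[Theorem 3.6]{Pom}. Theorem A applies whenever {\bf(G)} holds.

Let $\calC\subseteq\bbR$ be the set of atoms of $d\beta_1$ with mass at least $\frac\pi2$. It corresponds to the finitely many corners with angles at most $\frac\pi2$. Let $\nu$ be the measure $d\beta_1+d\beta_2$ with these atoms removed, and let $\Sigma:=\{e^{is}\,|\,s\in\supp\nu\}$. Finally, for a solution $\omega$ and $Z\in\bbD$, let
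\beq\label{1.2}
a(t,Z):=\frac1{2\pi}\int_\bbD\frac{1-|\zeta|^2}{|1-Z\bar\zeta|^2}\,J(\zeta)\,\omega(t,\calS(\zeta))\,d\zeta .
\eeq
The sign of $a$ near $\partial\bbD$ gives the direction in which the fluid slides along $\partial\Omega$.

\begin{theorem}\label{T1}
Assume {\bf(G)}, and let $\omega$ be a solution with initial condition $\omega_0\in L^\infty(\Omega)$.

(i) If $\omega_0\ge0$ or $\omega_0\le0$, then $\omega$ is the only solution with this initial condition. In particular, this holds on all bounded convex domains.

(ii) If $\Sigma=\emptyset$, then the same is true for every $\omega_0\in L^\infty(\Omega)$. In particular, this holds when $\partial\Omega$ is $C^{1,1/2}$.

(iii) More generally, let $T\in(0,\infty)$ and assume that each point of $\Sigma$ has a neighborhood $O$ such that $a\ge0$ on $[0,T]\times(O\cap\bbD)$ or $a\le0$ there. Then every solution with initial condition $\omega_0$ equals $\omega$ on $[0,T]$.
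\end{theorem}

{\it Remarks.} 1. The domain may have a dense set of corners, and uniqueness in (i) holds among solutions of arbitrary sign.
\smallskip

2. If all angles exceed $\frac\pi2$, then \eqref{3.2} below and Jensen's inequality give $J\in L^r(\bbD)$ for some $r>2$, so $a$ is continuous on $[0,\infty)\times\bar\bbD$. For an arbitrary $\omega_0$, part (iii) then gives uniqueness up to the first time at which $a$ vanishes somewhere on $\Sigma$.
\smallskip

3. We do not settle the case of sign-changing solutions whose direction of motion reverses at a point of $\Sigma$. That case remains open even for one obtuse corner.
\smallskip

Our second main result shows that the exponent $\frac12$ in {\bf(G)} cannot be lowered. It also shows that Theorem A becomes false if constancy of $\omega_0$ is given up near just one boundary point.

\begin{theorem}\label{T2}
For each $\alpha\in(0,\frac12)$ there are a bounded simply connected $C^{1,\alpha}$ domain $\Omega$, with $\bar\beta$ locally $\alpha$-H\"older, and a function $\omega_0:\Omega\to[\frac12,\frac32]$ that is the initial condition of two different solutions. Moreover, there is $p_0\in\partial\Omega$ such that $\partial\Omega\setminus\{p_0\}$ is $C^\infty$ and $\supp(\omega_0-1)\cap\partial\Omega=\{p_0\}$, and we have $|\omega_0-1|\le C\dist(\cdot,\partial\Omega)^\gamma$ for some $C,\gamma>0$.
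\end{theorem}

\begin{cor}
Let $\alpha\in(0,1]$. Solutions are unique for all bounded initial vorticities on all bounded simply connected $C^{1,\alpha}$ domains if and only if $\alpha\ge\frac12$.
\end{cor}

The idea behind Theorem \ref{T1} is that a particle which keeps its direction of motion crosses each corner only once per revolution. At conformal distance $y$ from the boundary, an obtuse corner stretches vectors by at most about $y^{-\gamma}$, with $\gamma<1$. We absorb this stretching into a weight that decreases along trajectories, and $\gamma<1$ is exactly what makes it a Muckenhoupt weight. The term $\beta_3$ is handled by an infinitesimal version of the change of variables of Agrawal and Nahmod \cite{AN2}. A time-dependent weight of a different kind was used in \cite{AN1}. Bounding a difference of velocities in $L^2$ by a displacement is in the spirit of Loeper \cite{Loe}, and the last step of the proof is Yudovich's.

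Theorem \ref{T2} uses the fact that a short wavy piece of the boundary, rougher than $C^{1,1/2}$, strongly shears the fluid that passes it. A sequence of such pieces amplifies a perturbation from arbitrarily small scales up to a fixed one. The way the shear unmixes a prepared vorticity pattern is the Orr mechanism, and the cascade resembles the echo chains of inviscid damping (see \cite{BM}). Compactness is also used to deduce non-uniqueness in \cite{Coi}.

\medskip
\noindent{\bf Organization of the Paper}
\medskip

Section \ref{S2} derives Theorem \ref{T1} from Lemma \ref{L1}, which supplies the weight and is proved in Section \ref{S3}. Section \ref{S4} proves Theorem \ref{T2}, and the domain used there is constructed in Section \ref{S5}.

\section{Proof of Theorem \ref{T1}}\label{S2}

Part (ii) is a special case of (iii). So is (i), because Theorem A shows that $\omega$, and hence $a$, has the sign of $\omega_0$. We therefore only prove (iii).

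Recall that $W>0$ is an $A_2$ weight on $\bbR^2$ if the product of the averages of $W$ and $W^{-1}$ over a disc is bounded uniformly over all discs. The key step is to find a metric, comparable to such a weight, in which the flow expands vectors only at an exponentially integrable rate.

\begin{lemma}\label{L1}
If {\bf(G)} holds, then every solution has a bounded velocity. Under the hypotheses of Theorem \ref{T1}(iii), there are also constants $C,c>0$ and $r>1$, a function $g\ge1$ on $[0,T]\times\Omega$, a smooth $W:\Omega\to(0,\infty)$, and a smooth Riemannian metric $|\cdot|_p$ on $\Omega$ with the following properties.

(a) $\int_\Omega e^{cg(t,p)}dp\le C$ for $t\in[0,T]$, and $|Du|\le Cg+C_K$ on $[0,T]\times K$ for each compact $K\subseteq\Omega$.

(b) $W\in L^r(\Omega)$, the function $W\circ\calS$ extends to an $A_2$ weight on $\bbR^2$, and
\[
C^{-1}W(p)|\xi|^2\le|\xi|_p^2\le CW(p)|\xi|^2\qquad\forall(p,\xi)\in\Omega\times\bbR^2.
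\]

(c) For a.e.~$p\in\Omega$, each solution to $\dot\xi=Du(t,X_t^p)\xi$ satisfies
\[
\frac d{dt}|\xi|_{X_t^p}\le Cg(t,X_t^p)\,|\xi|_{X_t^p}\qquad\text{for a.e. }t\in[0,T].
\]
\end{lemma}

Let $\omega'$ be another solution with initial condition $\omega_0$, with velocity $u'=\nabla^\perp\psi'$. Then $\rho:=\omega-\omega'$ and $w:=u-u'$ satisfy
\beq\label{2.1}
\partial_t\rho+\nabla\cdot(\rho u)+\nabla\cdot(\omega'w)=0,\qquad\rho(0,\cdot)=0.
\eeq
It suffices to show that $\rho=0$ on $[0,T_0]$ for some $T_0\in(0,T]$ depending only on the constants in Lemma \ref{L1} and on bounds for the two solutions, since the argument can then be iterated. By Jensen's inequality, (a), and preservation of measure,
\beq\label{2.2}
\int_\Omega\exp\Big(\frac c{T_0}\int_0^{T_0}g(s,X_s^p)\,ds\Big)dp\le C.
\eeq

For a.e.~$p$, let $A(t,s,p)$ be the propagator from time $s$ to time $t$ of the linear ODE in (c). With $C_1$ the constant from (c), define a vector field $\xi$ and a function $F$ by
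\begin{align*}
\xi(t,X_t^p)&:=\int_0^tA(t,s,p)\,(\omega'w)(s,X_s^p)\,ds,\\
F(t,p)&:=\int_0^t\exp\Big(C_1\int_s^tg(s',X_{s'}^p)\,ds'\Big)\,(W^{1/2}|w|)(s,X_s^p)\,ds .
\end{align*}
Properties (b) and (c) give
\beq\label{2.3}
(W^{1/2}|\xi|)(t,X_t^p)\le CF(t,p).
\eeq
Since $w$ is bounded and $W^{1/2}\in L^{2r}(\Omega)$, H\"older's inequality and \eqref{2.2} show that for small $T_0$,
\beq\label{2.4}
\sup_{t\le T_0}\|F(t,\cdot)\|_{L^{r+1}}<\infty .
\eeq

We claim that if $T_0$ is small, then
\beq\label{2.5}
\rho(t,\cdot)=-\nabla\cdot\xi(t,\cdot)\qquad\text{for }t\le T_0
\eeq
in the sense of distributions on $\Omega$. Fix $t$ and $\varphi\in C_0^\infty(\Omega)$, and let $u^k$ be spatial mollifications of $u$. Let $Y_s^k(q)$ and $Y_s(q)$ be the trajectories of $u^k$ and $u$ that are at $q$ at time $t$. By Osgood's lemma, $Y^k\to Y$ uniformly on $[0,t]\times\supp\varphi$, so these trajectories stay in one compact subset of $\Omega$ for large $k$. Let $A^k(s,q):=DY_s^k(q)^{-1}$, which is the propagator from time $s$ to time $t$ of the linearized ODE along $Y^k(q)$. Testing \eqref{2.1} with $\varphi\circ(Y_s^k)^{-1}$ yields
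\beq\label{2.6}
\int_\Omega\rho(t,\cdot)\varphi\,dq=\int_0^t\!\!\int_\Omega\nabla\varphi(q)\cdot A^k(s,q)\big[\omega'w+\rho(u-u^k)\big](s,Y_s^k(q))\,dq\,ds .
\eeq

All these flows preserve measure. Approximation by continuous functions therefore shows that $f^k(s,Y^k_s)\to f(s,Y_s)$ in $L^1([0,t]\times\supp\varphi)$ whenever $f^k\to f$ in $L^1_{\rm loc}([0,t]\times\Omega)$. This applies to the bounded bracket in \eqref{2.6}. It also applies to $Du^k$, so a subsequence of $A^k$ converges a.e.~to the propagator along $Y$. Moreover, $|A^k|\le\exp\int_0^t|Du^k(s,Y_s^k)|\,ds$ is bounded in $L^2$ by Jensen's inequality and (a). The smallness of $T_0$ needed here does not depend on $\varphi$, because the constant multiplying $g$ in (a) does not depend on $K$. We can thus pass to the limit in \eqref{2.6}, which gives \eqref{2.5}.

Next we show that
\beq\label{2.7}
\int_\Omega W|w(t,\cdot)|^2dp\le C\int_\Omega W|\xi(t,\cdot)|^2dp .
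\eeq
Let $\phi:=(\psi-\psi')\circ\calS\in H_0^1(\bbD)$ and $\tilde\xi:=(D\calS)^T(\xi\circ\calS)$. Then \eqref{2.5} becomes $\Delta\phi=-\nabla\cdot\tilde\xi$, and \eqref{2.7} says that $\nabla\phi$ is bounded by $\tilde\xi$ in $L^2(\bbD,W\circ\calS)$. This space embeds in $L^s(\bbD)$ for some $s\in(1,2)$, by the reverse H\"older inequality for $(W\circ\calS)^{-1}$. The Dirichlet problem has at most one solution in $W_0^{1,s}(\bbD)$, so $\phi$ is given by the Green's function $\frac1{2\pi}\ln\big|\frac{Z-\zeta}{1-Z\bar\zeta}\big|$.

Differentiating that formula expresses $\nabla\phi$ through the components of $\tilde\xi$ and their images under the operators with kernels ${\rm p.v.}\,(Z-\zeta)^{-2}$ and $(1-Z\bar\zeta)^{-2}$. These are the Beurling transform and the Bergman projection. Both are bounded on $L^2$ with any $A_2$ weight, by the theorems of Coifman--Fefferman \cite{CF} and B\'ekoll\'e--Bonami \cite{BB}, respectively. This proves \eqref{2.7}.

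Finally, let $E(t):=\int_\Omega F(t,p)^2dp$. We have $\partial_tF=C_1gF+W^{1/2}|w|$, with $g,W,w$ evaluated along $X_t^p$. Hence \eqref{2.3}, \eqref{2.7}, and $g\ge1$ give, for any $k\ge1$,
\[
E'\le C\int_\Omega gF^2dp\le CkE+C\int_{\{g>k\}}gF^2dp\le CkE+Ce^{-c'k}.
\]
The last step uses (a), \eqref{2.4}, and H\"older's inequality, and $C,c'>0$ do not depend on $k$. So $E(t)\le Ce^{(Ct-c')k}$, and letting $k\to\infty$ shows that $E(t)=0$ for $t<\min\{T_0,c'/C\}$. Then $\rho(t,\cdot)=0$ for these $t$ by \eqref{2.3} and \eqref{2.5}, and the proof is complete.

\section{Proof of Lemma \ref{L1}}\label{S3}

We first fix coordinates that will be used in the rest of the paper. With $\bbT:=\bbR/2\pi\bbZ$, parametrize $\Omega\setminus\{\calS(0)\}$ by $p=\calS(e^{iz})$, where $z=x+iy\in\bbT\times(0,\infty)$. Let
\[
\mu(z):=e^{-2y}J(e^{iz})\qquad\text{and}\qquad U(t,z):=\nabla_z^\perp\big[\psi(t,\calS(e^{iz}))\big].
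\]
In these coordinates the area element is $\mu\,dz$, and particles move with velocity $v:=U/\mu$.

In this section constants may depend on $\calS$ and on the solution. We write $Z=e^{iz}$, $d:=1-|Z|$, and $L:=\ln\frac4d$. Note that $d$ is comparable to $y$ when $y\le1$.

\medskip
\noindent{\bf Estimates on the Riemann Mapping and the Velocity}
\medskip

For regulated domains, \cite[Theorem 3.15]{Pom} gives
\[
\ln\calS'(Z)=\ln|\calS'(0)|+\frac i{2\pi}\int_0^{2\pi}\frac{e^{is}+Z}{e^{is}-Z}\Big(\bar\beta(s)-s-\frac\pi2\Big)ds .
\]
Subtract a linear function from each $\beta_k$ to make it periodic, and integrate by parts in the terms with $\beta_1$ and $\beta_2$, as in \cite[Section 4]{HZ1}. This yields
\beq\label{3.1}
\ln|\calS'(Z)|=-\frac1\pi\int_{(0,2\pi]}\ln|e^{is}-Z|\,d(\beta_1-\beta_2)(s)+H(Z),\qquad|\nabla H|\le Cd^{-1/2},
\eeq
where the harmonic function $H$ comes from $\beta_3$. Both $H$ and, by Dini continuity, the integral against $d\beta_2$ are bounded. Hence
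\beq\label{3.2}
C^{-1}J_0\le J\le CJ_0,\qquad\text{where}\quad J_R(Z):=\exp\Big(-\frac2\pi\int_{(0,2\pi]}\ln\big(|e^{is}-Z|+R\big)\,d\beta_1(s)\Big).
\eeq
From \eqref{3.1} we also have $|\nabla\ln J|\le C/d$.

All atoms of $d\beta_1$ have mass less than $\pi$. So there are $\delta_0\in(0,1)$ and $\gamma_0\in(0,2)$ such that $I_Z:=\{s\in(0,2\pi]\,|\,|e^{is}-Z|\le2\delta_0\}$ satisfies $\frac2\pi d\beta_1(I_Z)\le\gamma_0$ for all $Z\in\bbD$. We claim that for $R\in(0,2]$ and $s\in\calC$,
\beq\label{3.3}
\begin{gathered}
\int_{B(Z,R)\cap\bbD}J(\zeta)\,d\zeta\le CR^2J_R(Z),\\
J_R(Z)\le C\min\{J(Z),R^{-\gamma_0}\},\qquad J_R(Z)\le C\,\frac{|Z-e^{is}|}R\,J(Z).
\end{gathered}
\eeq
The bounds on $J_R$ follow directly from \eqref{3.2}, the last one because $\frac2\pi d\beta_1(\{s\})\ge1$. The first bound is clear for $R>\delta_0$, since $\int_\bbD J=|\Omega|$. For $R\le\delta_0$ and $\zeta\in B(Z,R)\cap\bbD$ we have
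\[
\frac{J_0(\zeta)}{J_R(Z)}\le\exp\Big(\frac2\pi\int_{(0,2\pi]}\ln\Big(1+\frac{2R}{|e^{is}-\zeta|}\Big)d\beta_1(s)\Big).
\]
The contribution of $s\notin I_Z$ is bounded. By Jensen's inequality, that of $I_Z$ is at most an average over $s$ of $(1+2R|e^{is}-\zeta|^{-1})^{\gamma_0}$. Its integral over $B(Z,R)$ is at most $CR^2$, which proves \eqref{3.3}.

Summing \eqref{3.3} over dyadic $R$, and using also $J_R\le CJ^{1/2}R^{-\gamma_0/2}$, we obtain
\begin{gather}
\int_\bbD\frac{J(\zeta)}{|Z-\zeta|}\,d\zeta\le C\min\Big\{J(Z),\ J(Z)^{1/2},\ J(Z)L\min_{s\in\calC}|Z-e^{is}|\Big\},\label{3.4}\\
\int_\bbD\frac{J(\zeta)}{|Z-\zeta|\,(d+|Z-\zeta|)}\,d\zeta\le CJ(Z)L .\label{3.5}
\end{gather}
(Here and below, bounds and terms involving $\calC$ are omitted if $\calC=\emptyset$.)

The function $\tilde\psi:=\psi\circ\calS$ satisfies
\beq\label{3.6}
2\partial_Z\tilde\psi=\frac1{2\pi}\int_\bbD\Big(\frac1{Z-\zeta}+\frac{\bar\zeta}{1-Z\bar\zeta}\Big)J(\zeta)\,\omega(t,\calS(\zeta))\,d\zeta,
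\eeq
and we have $|1-Z\bar\zeta|\ge\max\{|Z-\zeta|,d,1-|\zeta|\}$. So $|u|=J^{-1/2}|\nabla\tilde\psi|$ is bounded by \eqref{3.4}.

Let $g:=L+J^{-1}|D^2\tilde\psi|$, regarded as a function on $[0,T]\times\Omega$. The chain rule gives $|Du|\le Cg+C_K$ on compact sets $K$. Cover $\bbD$ with bounded overlap by discs of the form $B=B(Z_0,\frac14(1-|Z_0|))$. On each doubled disc $2B$, the function $J$ is comparable to $J(Z_0)$. By \eqref{3.5} and \eqref{3.6}, on $B$ we have
\[
|D^2\tilde\psi|\le C\big|\mathfrak B\big(1_{2B}\,J\,\omega\circ\calS\big)\big|+CJL,
\]
where $\mathfrak B$ is the Beurling transform. If $f$ is supported in $2B$ and $|f|\le1$, then $\int_Be^{c|\mathfrak Bf|}\le C|B|$ by the John--Nirenberg inequality. Summing over $B$ gives $\int_\Omega e^{cg}dp\le C\int_\bbD d^{-Cc}J\,dZ$ for all small $c>0$. This is finite for small $c$, because \eqref{3.2} and Jensen's inequality show that $J\in L^s(\bbD)$ when $1\le s<2/\gamma_0$. So (a) holds.

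Next, $U_1-iU_2=2Z\partial_Z\tilde\psi$. Its kernel differs from that in \eqref{1.2} by $\frac1{2\pi}$ times
\[
\frac{1-|\zeta|^2}{1-Z\bar\zeta}\Big(\frac Z{Z-\zeta}-\frac1{1-\bar Z\zeta}\Big)=\frac{\zeta\,(1-|\zeta|^2)(1-|Z|^2)}{(Z-\zeta)\,|1-Z\bar\zeta|^2}.
\]
Therefore \eqref{3.4} and \eqref{3.5} show that for $y\le1$,
\beq\label{3.7}
\Big|v_1-\frac a\mu\Big|+|v_2|\le CyL,\qquad|v|\le C,\qquad|v|\le CL\dist(z,\calC),\qquad|DU|\le C\mu g .
\eeq
The bound on $v_2$ is essentially the Dini case of \cite[Lemma 2.1]{HZ1}.

\medskip
\noindent{\bf Construction of the Weight}
\medskip

All atoms of $\nu$ have mass less than $\frac\pi2$, and all atoms of $\nu+d\beta_1$ have mass less than $\pi$. Hence there are $\eps>0$ and $\gamma\in(0,1)$ such that for all small $\delta>0$ and all intervals $I$ of length $4\delta$,
\beq\label{3.8}
b_I:=\frac{2(1+\eps)}\pi\nu(I)\le\gamma\qquad\text{and}\qquad b_I+\frac2\pi d\beta_1(I)\le2\gamma .
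\eeq
Since $\Sigma$ is compact, for small $\delta$ there is also a periodic Borel function $\varsigma:\supp\nu\to\{\pm1\}$ such that $\varsigma(s)a(t,e^{iz})\ge0$ whenever $|x-s|\le\delta$, $y\le\delta$, and $t\le T$. For such $s,z,t$, the first bound in \eqref{3.7} gives
\beq\label{3.9}
|v_1|-\varsigma(s)v_1\le CyL .
\eeq
This is the only use of the sign hypothesis. One more smallness condition on $\delta$ appears in \eqref{3.14} below.

Let $\chi\in C_0^\infty((-\delta,\delta);[0,1])$ equal $1$ on $[-\frac\delta2,\frac\delta2]$, and define
\[
\ln W(z):=-\frac{2(1+\eps)}\pi\,\chi(y)\int_\bbR\varsigma(s)\,\chi(x-s)\arsinh\frac{x-s}y\,d\nu(s).
\]
Then $W=1$ for $y\ge\delta$, and differentiation gives
\begin{gather}
|\partial_y\ln W|\le\frac\gamma y+C,\qquad|\partial_x\ln W|\le\frac Cy,\label{3.10}\\
\partial_x\ln W=-\frac{2(1+\eps)}\pi\int_\bbR\frac{\varsigma(s)\chi(x-s)}{|z-s|}\,d\nu(s)+O(L)\qquad\text{for }y\le\tfrac\delta2 .\label{3.11}
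\end{gather}

Extend $W$ evenly in $y$, that is, by reflection across $\partial\bbD$. By \eqref{3.10}, it is comparable to a constant on each square whose distance from $\{y=0\}$ exceeds its side. On any other square with side $R\le1$, \eqref{3.10} gives $(W/W_0)^{\pm1}\le C(R/|y|)^\gamma$ for some constant $W_0$. Since $\gamma<1$ and $W=1$ outside an annulus, we obtain an $A_2$ weight in the $Z$-plane.

If $|x-x_0|\le\delta$, $y\le1$, and $I:=[x_0-2\delta,x_0+2\delta]$, then $W\le Cy^{-b_I}$. By \eqref{3.2} and Jensen's inequality, $\mu$ is there at most $C$ times an average over $s\in I$ of $|z-s|^{-2d\beta_1(I)/\pi}$. So \eqref{3.8} shows that $W^r\mu$ is integrable for $r\in(1,1/\gamma)$. That is, $W\in L^r(\Omega)$.

\medskip
\noindent{\bf Construction of the Metric}
\medskip

Write $m:=\frac12\ln\mu=m_1+m_2$, where $m_1$ is the integral term in \eqref{3.1} and $m_2:=H(e^{iz})-y$. For $y\le1$ we have $|\nabla m|\le C/y$ and $|\nabla m_2|\le Cy^{-1/2}$, as well as
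\beq\label{3.12}
|\nabla m_1|\le\frac1\pi\int_\bbR\frac{\chi(x-s)}{|z-s|}\,d\nu(s)+\frac C{\dist(z,\calC)}+C .
\eeq

For a vector $\xi$ at $p=\calS(e^{iz})$, let $\hat\xi$ be $e^m$ times its expression in the coordinates $(x,y)$, so that $|\hat\xi|=|\xi|$. Since $Dv=\mu^{-1}DU-2v\otimes\nabla m$, the ODE in (c) and \eqref{3.7} give for $y\le1$,
\beq\label{3.13}
\frac d{dt}\hat\xi=(v\cdot\nabla m)\hat\xi-2(\hat\xi\cdot\nabla m)v+O(g|\xi|)=v_1\Gamma(m)\hat\xi+O(g|\xi|),
\eeq
where
\[
\Gamma(f):=\begin{pmatrix}-\partial_xf&-2\partial_yf\\0&\partial_xf\end{pmatrix}.
\]
The symmetric part of $\Gamma(f)$ has eigenvalues $\pm|\nabla f|$.

We remove $\Gamma(m_2)$ by a change of frame. For $y\le\delta$, let
\[
n(z):=m_2(z)-m_2(z+i\delta),\qquad k(z):=\int_y^\delta\partial_x(e^{2n})(x,y')\,dy',\qquad M:=\begin{pmatrix}e^n&ke^{-n}\\0&e^{-n}\end{pmatrix}.
\]
Then $|\nabla n|\le C_0y^{-1/2}$ and $|n|+|k|\le C_0\delta^{1/2}$, with $C_0$ independent of $\delta$. So if $\delta$ is small, then $\|M-{\rm Id}\|\le\frac12$ and
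\beq\label{3.14}
|\eta\cdot M\Gamma(m_1)M^{-1}\eta|\le(1+\eps)|\nabla m_1|\,|\eta|^2\qquad\forall\eta\in\bbR^2 .
\eeq
Because $n$ is harmonic, $\Delta e^{2n}=4e^{2n}|\nabla n|^2=O(1/y)$. This is where the exponent $\frac12$ is used. It follows that
\[
\partial_xk=\int_y^\delta(\Delta-\partial_y^2)(e^{2n})(x,y')\,dy'=\partial_y(e^{2n})+O(L),
\]
and therefore
\beq\label{3.15}
\partial_xM+M\Gamma(n)=\begin{pmatrix}0&e^{-n}\big(\partial_xk-\partial_y(e^{2n})\big)\\0&0\end{pmatrix}=O(L).
\eeq
We also have $|\partial_yM|\le Cy^{-1/2}$ and $|\nabla(m_2-n)|\le C$.

Now define
\[
|\xi|_p^2:=W\,\big|\hat\xi+\chi(y)(M-{\rm Id})\hat\xi\big|^2,
\]
which is the Euclidean metric for $y\ge\delta$. Then (b) holds. On the compact subset of $\Omega$ complementary to $\{y<\frac\delta2\}$, property (c) follows from (a) and boundedness of $u$. When $y<\frac\delta2$, the vector $\eta:=M\hat\xi$ satisfies
\[
\dot\eta=v_1M\Gamma(m_1)M^{-1}\eta+O(g|\eta|)
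\]
by \eqref{3.7}, \eqref{3.13}, and \eqref{3.15}. Using \eqref{3.14}, and then \eqref{3.7} and \eqref{3.10}--\eqref{3.12}, we get
\begin{align*}
\frac d{dt}\ln\big(W|\eta|^2\big)&\le2(1+\eps)|v_1||\nabla m_1|+v\cdot\nabla\ln W+Cg\\
&\le\frac{2(1+\eps)}\pi\int_\bbR\chi(x-s)\,\frac{|v_1|-\varsigma(s)v_1}{|z-s|}\,d\nu(s)+Cg .
\end{align*}
By \eqref{3.9} and $|z-s|\ge y$, this is at most $Cg$. So (c) holds, and Lemma \ref{L1} is proved.

\section{Proof of Theorem \ref{T2}}\label{S4}

We keep the coordinates $z=x+iy$ and the functions $\mu,U$ from the start of Section \ref{S3}. All other notation is new.

Here is the plan. Small packets of vorticity at heights $h_j\to0$ travel together along the boundary. Packet $j$ crosses a wavy piece of the boundary at a time close to $2^{1-j}$, and is sheared there by a large factor $S_j$. Before that, packet $j+1$ displaces it vertically by a tiny amount. The shear turns this into a much larger horizontal displacement, which changes the velocity that packet $j$ exerts on packet $j-1$ at leading order. As a result, deleting packet $N$ affects the first packet by an amount independent of $N$.

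Let $\sigma:=\frac{1-2\alpha}{10}$ and $\eta:=\frac\sigma{10}$, and put
\[
\Lambda_j:=(1+\eta)^j,\qquad h_j:=e^{-\Lambda_j},\qquad S_j:=h_j^{-\sigma},\qquad\ell_j:=h_j^{8\sigma},\qquad x_j:=2^{-j}.
\]
We use the indices $j\ge j_0$, with $j_0$ large. From now on, constants depend only on $\alpha$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $j_0\to\infty$, uniformly in $j\ge j_0$ and in all other variables, and $f\ll f'$ means $f=o(1)f'$. We will often use $j\Lambda_j2^{-j}=o(1)$. Let
\[
Q_j:=[x_j-2\ell_j,x_j+2\ell_j]\times[0,\tfrac12h_{j-1}]\qquad\text{and}\qquad\Pi:=(\bbT\times[0,1])\setminus\bigcup_{j\ge j_0}Q_j .
\]
The following lemma, proved in Section \ref{S5}, provides the domain. The function $\tau_j$ in it is a local form of the variable used in \cite{AN2}.

\begin{lemma}\label{L2}
For each large $j_0$ there is a conformal map $\calS$ on $\bbD$, smooth on $\bar\bbD\setminus\{1\}$ and with $\|\calS'-1\|_{C^\alpha(\bar\bbD)}=o(1)$, such that the following hold.

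(a) On $\Pi$, the function $\mu$ is $C$-Lipschitz and $\mu=1+O(y)$.

(b) For each $j\ge j_0$ there are smooth functions $\tau_j(x,y)$ and $\Theta_j(y)$, defined for $|x-x_j|\le4\ell_j$ and $y\in[\frac23h_j,2h_j]$, such that
\begin{gather*}
\partial_x\tau_j=\mu+O(h_j),\qquad\partial_y\tau_j=O(S_j),\qquad|\tau_j-x|+|\Theta_j|=O(S_jh_j),\\
\tau_j=\begin{cases}x+O(h_j^2)&\text{if }x<x_j-2\ell_j,\\x+\Theta_j(y)+O(h_j^2)&\text{if }x>x_j+2\ell_j,\end{cases}\qquad\quad\Theta_j'(y)=-(1+o(1))S_je^{2-2y/h_j}.
\end{gather*}
\end{lemma}

Let $\Omega:=\calS(\bbD)$ and $p_0:=\calS(1)$. This domain has the regularity claimed in Theorem \ref{T2}, and Theorem A applies to it.

\medskip
\noindent{\bf Motion of Particles Near the Boundary}
\medskip

All solutions below satisfy $0\le\omega\le2$. We have
\[
U(t,z)=\int K(z,z')\,\omega(t,z')\mu(z')\,dz',\qquad K(z,z'):=\frac1{2\pi}\nabla_z^\perp\ln\left|\frac{\sin\frac12(z-z')}{\sin\frac12(z-\bar z')}\right| .
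\]
For $y,y'\le1$ we have $|K|\le C|z-z'|^{-1}$ and $|\nabla_{z,z'}K|\le C|z-z'|^{-2}$, with distances measured on the cylinder. Taylor expansion in $y'$ gives
\beq\label{4.1}
K(z,z')=y'\big[\calK(z-z')+o(|z-z'|^{-2})\big]\qquad\text{if }y'\ll y\text{ and }|z-z'|\ll1,
\eeq
where $\calK(z):=-\nabla^\perp\frac y{\pi|z|^2}$ is smooth away from $0$ and homogeneous of degree $-2$.

Since $J$ is bounded, $U$ is uniformly bounded and log-Lipschitz in $z$ on $\{y\le1\}$, and $U_2=0$ on $\{y=0\}$. Hence $|\dot y|\le Cy\ln\frac2y$ along trajectories. In particular, if the height of a particle is comparable to $h_j$, then it changes by only $o(h_j)$ in time $O(2^{-j})$. Particles starting below height $\frac32h_j$ thus stay below $2h_j$ for such times.

The family of all solutions with $0\le\omega\le2$ is also compact. Indeed, \eqref{1.1} makes them equicontinuous in time with values in weak $L^2(\Omega)$, and the map $\omega\mapsto U$ is compact. So every sequence has a subsequence that converges in that space, locally uniformly in time. Along it, $U$ converges uniformly on $[0,T]\times\{y\le1\}$ for each $T$, and the limit is a solution.

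Let $\calJ_0(r):=\frac1{2\pi}\int_0^{2\pi}e^{ir\sin s}ds$ be the Bessel function, and fix $\kappa\ge1$ such that $|\calJ_0(r)|\le\frac14$ for all $r\ge\frac\kappa2$. Define
\begin{gather*}
d_j:=\frac{S_{j+1}h_{j+1}}{4(j+1)},\qquad c_j:=-\sum_{i>j}\Theta_i(h_i),\qquad R_j:=\Big\{|x-c_j|\le d_j,\ |y-h_j|\le\frac{h_j}j\Big\},\\
r_j:=\frac{\kappa h_{j-1}}{S_j},\qquad V_j:=2^jr_j,\qquad\lambda_j:=\frac{eV_{j-1}h_{j-1}S_j}{2d_jh_j}.
\end{gather*}
Packet $j$ will have amplitude $\lambda_j$, and it will be displaced by about $r_j$ at a speed of about $V_j$. From $h_{j+1}=h_j^{1+\eta}$ we get
\beq\label{4.2}
h_j^{1+\sigma}\le r_j,\qquad jr_j\ll\min\{r_{j-1},h_{j+1}\},\qquad h_{j-1}\ll d_j,\qquad|c_j|+d_j\le Cjd_j\ll S_jh_j\ll\ell_j .
\eeq
We also have $\lambda_j=e\kappa(j+1)2^jh_j^{\sigma'}$ with
\[
\sigma'=\frac1{(1+\eta)^2}+\frac{1+\sigma}{1+\eta}-(1+\sigma)-(1-\sigma)(1+\eta)\ge\sigma-4\eta,
\]
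so $\lambda_j$ is decreasing and $\lambda_j\le h_j^{\sigma/2}$. Finally,
\beq\label{4.3}
\frac{\lambda_{j+2}h_{j+2}^2}{h_jV_j}\le Cj\,\frac{h_j}{h_{j-1}}\,\frac{h_{j+1}}{h_j}\,\frac{h_{j+2}}{h_{j+3}}=Cj\Big(\frac{h_{j-1}h_j}{h_{j+2}}\Big)^\eta=o(1).
\eeq

Fix $N>j_0$. Let $E_j:=[-S_jh_j,S_jh_j]\times[\frac34h_j,\frac32h_j]$ and
\[
\calX_N:=\Big\{1+\sum_{j=j_0}^Nf_j\ \Big|\ |f_j|\le\lambda_j1_{E_j}\Big\}.
\]
By Theorem A, each $\omega_0\in\calX_N$ determines a unique solution. For this solution, let $q$ solve $\dot q=U_1(t,q,0)$ with $q(0)=0$. When $J\omega\equiv1$ we have $U_1=\frac12e^{-2y}$, and here $J\omega=1+o(1)$ uniformly, so $\dot q=\frac12+o(1)$. For $j\ge j_0-1$, define times $t_j<s_j$ by $q(t_j)=x_j-3\ell_j$ and $q(s_j)=x_j+3\ell_j$. Then
\beq\label{4.4}
t_j=(2+o(1))2^{-j},\qquad s_j-t_j\le C\ell_j,\qquad t_j-s_{j+1}=(1+o(1))2^{-j}.
\eeq
We write $\tx:=x-q(t)$ for the horizontal coordinate in the moving frame.

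\begin{lemma}\label{L3}
Let $q$ be as above, $j\ge j_0$, and $t_*\in[0,t_j]$. Consider any solution with $0\le\omega\le2$ such that $|U_1(t,q(t),0)-\dot q(t)|\le C\Lambda_jh_j$ on $[t_*,t_{j-1}]$. Take a particle that has $|\tx|\le2S_jh_j$ and $y\in[0.7h_j,1.6h_j]$ at some time in $[t_*,t_j]$. Then on each of the intervals $[t_*,t_j]$ and $[s_j,t_{j-1}]$, the particle stays in $\Pi$ and $\tx$ changes by $O(\Lambda_j2^{-j})(|\tx|+h_j)$. Moreover,
\beq\label{4.5}
\tx(s_j)=\tx(t_j)-\Theta_j(y(t_j))+o(h_j)\qquad\text{and}\qquad y(s_j)=y(t_j)+o(h_j/S_j).
\eeq
\end{lemma}

\begin{proof}
The height stays in $[\frac23h_j,2h_j]$, so the particle avoids each $Q_i$ with $i>j$. While it is in $\Pi$, Lemma \ref{L2}(a) and the log-Lipschitz bound give $|\frac d{dt}\tx|\le C\Lambda_j(|\tx|+h_j)$. Thus $|\tx|\le CS_jh_j\ll\ell_j$ persists, and the particle cannot enter any $Q_i$ with $i\le j$ during $[t_*,t_j]$.

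On $[t_j,s_j]$, as long as $|\tx|\le\ell_j$, Lemma \ref{L2}(b) and $|\dot y|\le C\Lambda_jh_j$ give
\[
\frac d{dt}(\tau_j-q)=U_1-\dot q+O(\Lambda_jS_jh_j)=O\big(\Lambda_j(|\tau_j-q|+S_jh_j)\big).
\]
So $\tx$ remains $O(S_jh_j)$. On this interval $\tau_j-q$ changes by $O(\ell_j\Lambda_jS_jh_j)=o(h_j)$, and $y$ changes by $O(\ell_j\Lambda_jh_j)=o(h_j/S_j)$. The particle is to the left of $Q_j$ at time $t_j$ and to the right of it at time $s_j$, so \eqref{4.5} follows. The interval $[s_j,t_{j-1}]$ is treated like $[t_*,t_j]$.
\end{proof}

Similarly, if two particles $z,z'$ of one solution stay in $\Pi$ during a subinterval of $[0,t_j]$, then $|\dot z-\dot z'|\le C\Lambda_j(|z-z'|+h_j)$. On that subinterval, therefore,
\beq\label{4.6}
z-z'\ \text{ changes by }\ o(|z-z'|+h_j).
\eeq

\medskip
\noindent{\bf Construction of Two Solutions}
\medskip

We want to prescribe packet $j$ at time $t_j$, just before it is sheared. Let
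\[
G_j(x,y):=\lambda_j1_{R_j}(x,y)\cos\frac{x-\Theta_j(y)}{h_{j-1}} .
\]
Given $\omega_0\in\calX_N$, let $\hat f_j(z)$ be the value of $G_j(\tx(t_j),y(t_j))$ for the particle starting at $z$. By Lemma \ref{L3} and \eqref{4.2}, every particle with $(\tx(t_j),y(t_j))\in R_j$ started in $E_j$. So $\omega_0\mapsto1+\sum_{j=j_0}^N\hat f_j$ maps $\calX_N$ into itself.

The set $\calX_N$ is convex, and it is compact and metrizable in the weak topology of $L^2(\Omega)$. Our map is continuous in this topology. Indeed, if the data converge weakly, then compactness and uniqueness show that the fields $U$ converge uniformly. Then $q$, the times $t_j$, and all trajectories converge too. Since $G_j$ is continuous off a null set and the flows preserve measure, the functions $\hat f_j$ converge almost everywhere.

By the Schauder--Tychonoff theorem there is a fixed point. Let $\omega^A$ be the corresponding solution, and let $q,t_j,s_j,\tx$ refer to it from now on. We call the particles starting in $E_j$ {\it packet $j$}. Then $\omega^A=1+\sum_{j=j_0}^N\omega_j^A$, where $\omega_j^A$ is carried by packet $j$ and
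\beq\label{4.7}
\omega_j^A(t_j,z)=G_j(\tx,y).
\eeq

Let $\omega^B$ be the solution that equals $\omega^A-\omega_N^A$ at time $s_N$. It is obtained by solving \eqref{1.1} forward and backward from that time. Until the last paragraph of this section, we only consider $t\ge s_N$. We match the particles of the two solutions by their positions at time $s_N$, and denote their trajectories by $z^A,z^B$. Then $\omega^B=1+\sum_j\omega_j^B$, with $\omega_N^B=0$. For $*\in\{A,B\}$, let $U^{*,j}$ be the part of $U^*$ generated by $\omega_j^*$. For $j<N$, let $D_j(t)$ be the supremum of $|z^A(t)-z^B(t)|$ over the packets $j_0,\dots,j$, with $D_{j_0-1}:=0$.

Split the Biot--Savart integral at distance $2D_j$ from $z$, and use the bounds on $K$ and preservation of measure. This gives the usual estimate
\beq\label{4.8}
\sup_{y\le1}\Big|\sum_{i\le j}(U^{A,i}-U^{B,i})\Big|\le CD_j\big(1+|\ln D_j|\big).
\eeq

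We claim that for $j_0\le j<N$ and $t\in[s_N,t_{j-1}]$,
\beq\label{4.9}
D_{j-1}\le h_j\qquad\text{and}\qquad\sup_{y\le1}|U^A-U^B|\le C\Lambda_jh_j,
\eeq
so that Lemma \ref{L3} applies to packet $j$ of $\omega^B$ as well, with $t_*=s_N$. Assume this for all smaller indices. Then the packets $i<j$ of both solutions stay in $\Pi$ until time $t_{j-1}$. The other packets lie in $\{y\le2h_j\}$ and generate fields of size $O(\Lambda_jh_j)$. So by \eqref{4.8}, both $|U^A-U^B|$ and, for packets $i<j$, $|\dot z^A-\dot z^B|$ are at most $C\Lambda_j(D_{j-1}+h_j)$. This $C$ does not depend on the earlier steps. Gr\"onwall's inequality now gives $D_{j-1}=o(h_j)$, and \eqref{4.9} follows.

\medskip
\noindent{\bf Propagation of the Perturbation Through the Scales}
\medskip

We first show that $\omega^A$ and $\omega^B$ move packet $j$ differently only because of packet $j+1$, up to small errors.

\begin{lemma}\label{L4}
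Let $j_0\le j<N$. Then $D_j(s_{j+1})=o(r_j)$ and
\beq\label{4.10}
\int\frac{y'\,|\omega_{j+1}^*(s_{j+1},z')|}{|z-z'|^2}\,dz'\le CV_j\qquad\text{for }y\ge\tfrac12h_j\text{ and }*\in\{A,B\}.
\eeq
Moreover, $D_j(t_j)\le Cr_j$, and each particle in the packets $j_0,\dots,j$ satisfies
\beq\label{4.11}
z^B(t_j)-z^A(t_j)=2^{-j}\,(U^{B,j+1}-U^{A,j+1})\big(s_{j+1},z^A(s_{j+1})\big)+o(r_j).
\eeq
\end{lemma}

\begin{proof}
We use downward induction on $j$. Let $i:=j+1$. If $i<N$, then the only information we take from the previous step is $D_i(t_i)\le ir_i$. This ensures that constants and errors do not accumulate.

If $i=N$, then $D_j(s_i)=0$. Otherwise, \eqref{4.9} and \eqref{4.2} give
\[
D_j(s_i)\le D_i(t_i)+C\ell_i\Lambda_ih_i=o(r_j).
\]

At time $t_i$, the support of $\omega_i^A$, and that of $\omega_i^B$ if $i<N$, lies within distance $ir_i$ of $R_i$ in the moving frame. By \eqref{4.5}, at time $s_i$ these supports lie in the band
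\[
\big\{|\tx+\Theta_i(y)-c_i|\le2d_i,\ \tfrac23h_i\le y\le2h_i\big\}.
\]
Its vertical sections have length at most $Cd_i/S_i$. So the integral in \eqref{4.10} is at most $C\lambda_ih_id_i(S_ih_j)^{-1}\le CV_j$.

Now let $t\in[s_i,t_j]$, and consider a particle in one of the packets $j_0,\dots,j$. On this interval the packets $j_0,\dots,i$ all lie in $\Pi$, and all packets lie within distance $o(1)$ of the origin. We split $\dot z^B-\dot z^A$ according to the source of the velocity.

The constant $1$ and the packets $j_0,\dots,j$ contribute $O(\Lambda_j(D_j+r_j))$. This follows from \eqref{4.8}, the log-Lipschitz bound, and Lemma \ref{L2}(a), since $|\ln r_j|\le C\Lambda_j$.

The packets with indices at least $j+2$ lie in $\{y\le2h_{j+2}\}$. By \eqref{4.1} and \eqref{4.3}, they contribute $O(\lambda_{j+2}h_{j+2}^2/h_j)=o(V_j)$.

It remains to consider $U^{*,i}(t,z^*(t))$, which we write as an integral over the particles $z'$ of packet $i$. Their heights change by factors $1+o(1)$, and $z^*-z'$ changes by $o(|z^*-z'|)$ due to \eqref{4.6}. Also $|z^B-z^A|=o(h_j)$ at time $s_i$. So \eqref{4.1} and \eqref{4.10} give
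\[
U^{*,i}(t,z^*(t))=U^{*,i}(s_i,z^A(s_i))+o(V_j)=O(V_j).
\]

Since $\mu=1+o(1)$ on the packets and $\Lambda_jr_j=o(V_j)$, we conclude that
\[
\dot z^B-\dot z^A=(U^{B,i}-U^{A,i})(s_i,z^A(s_i))+O(\Lambda_jD_j)+o(V_j).
\]
Gr\"onwall's inequality and \eqref{4.4} yield $D_j\le Cr_j$ on $[s_i,t_j]$. Then $\Lambda_jD_j=o(V_j)$, and integration gives \eqref{4.11}. Finally, $Cr_j\le jr_j$ when $j_0$ is large, which closes the induction.
\end{proof}

By \eqref{4.1} and \eqref{4.10}, if $|z|=o(1)$ and $y\ge\frac23h_j$, then
\beq\label{4.12}
U^{*,j+1}(s_{j+1},z+o(h_j))=U^{*,j+1}(s_{j+1},z)+o(V_j).
\eeq

For $j_0\le j<N$, label the particles that $\omega^A$ places in $R_j$ at time $t_j$ by their moving frame coordinates $(\xi,y)\in R_j$ at that time. Let $r_jF_j(\xi)$ be the value of $y^B(t_j)-y^A(t_j)$ for the particle $(\xi,h_j)$. Then $F_j$ is continuous and $|F_j|\le C$. By \eqref{4.6}, the particles $(\xi,y)$ and $(\xi,h_j)$ are $o(h_j)$ apart at time $s_{j+1}$. So \eqref{4.11} and \eqref{4.12} show that
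\beq\label{4.13}
y^B(t_j)-y^A(t_j)=r_j\big(F_j(\xi)+o(1)\big)\qquad\text{for all }(\xi,y)\in R_j .
\eeq
Let
\[
\calA_j:=\frac1{2d_j}\int_{c_j-d_j}^{c_j+d_j}e^{-i\kappa F_j(\xi)}\,d\xi\quad\text{for }j_0\le j<N,\qquad\text{and}\qquad\calA_N:=0 .
\]
This one number determines the effect of packet $j$ on packet $j-1$.

\begin{lemma}\label{L5}
Let $j_0<j\le N$. If $|\tx-c_{j-1}|\le2d_{j-1}$ and $y=h_{j-1}$, then
\beq\label{4.14}
(U_2^{B,j}-U_2^{A,j})(s_j,z)=V_{j-1}\Big[{\rm Im}\big((\calA_j-1)e^{i\tx/h_{j-1}}\big)+o(1)\Big].
\eeq
Moreover, $\calA_{j-1}=\calJ_0(\kappa|1-\calA_j|)+o(1)$.
\end{lemma}

\begin{proof}
Let $h:=h_{j-1}$, and assume first that $j<N$. For a label $(\xi,y')\in R_j$, put $\zeta:=\xi-\Theta_j(y')$. By \eqref{4.7}, this particle carries the value $\lambda_j\cos(\zeta/h)$ of $\omega_j^B$. We have $\Theta_j'=-(1+o(1))S_j$ at heights $(1+o(1))h_j$, and $S_jr_j=\kappa h$. Hence \eqref{4.5}, \eqref{4.13}, and $D_j(t_j)\le Cr_j$ give
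\[
\tx^B(s_j)=\zeta+\kappa hF_j(\xi)+o(h)\qquad\text{and}\qquad y^B(s_j)=(1+o(1))h_j .
\]
The area element is $\mu\,d\xi\,dy'=(1+o(1))S_j^{-1}d\xi\,d\zeta$.

We have $c_{j-1}=c_j-\Theta_j(h_j)$, $S_jh_j/j=4d_{j-1}$, and $d_j\ll d_{j-1}$. So for each $\xi$, the range of $\zeta$ contains $[c_{j-1}-3d_{j-1},c_{j-1}+3d_{j-1}]$. Since $h\ll d_{j-1}$, extending this range to $\bbR$ below causes an error $o(V_{j-1})$. Thus \eqref{4.1} gives
\[
U_2^{B,j}(s_j,z)=\frac{\lambda_jh_j}{S_j}\int_{c_j-d_j}^{c_j+d_j}\!\int_\bbR\calK_2\big(\tx-\zeta-\kappa hF_j(\xi),\,h\big)\cos\frac\zeta h\,d\zeta\,d\xi+o(V_{j-1}).
\]
The function $-\calK_2(\cdot,h)$ is the derivative of the Poisson kernel at height $h$. So the inner integral equals $(eh)^{-1}\sin(\tx/h-\kappa F_j(\xi))$, and the definition of $\lambda_j$ yields
\[
U_2^{B,j}(s_j,z)=V_{j-1}\big[{\rm Im}(\calA_je^{i\tx/h})+o(1)\big].
\]
This is trivially true for $j=N$ as well. For each $j\le N$, the same computation with $0$ in place of $F_j$ gives $U_2^{A,j}(s_j,z)=V_{j-1}[{\rm Im}\,e^{i\tx/h}+o(1)]$. This proves \eqref{4.14}.

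Now consider the particle with label $(\xi,h)\in R_{j-1}$, and let $\xi^-:=\tx^A(s_j)$. Lemma \ref{L3} and \eqref{4.2} give $|\xi^--\xi|\le Cj\Lambda_j2^{-j}d_{j-1}=o(d_{j-1})$, and its height at time $s_j$ is $(1+o(1))h$. So \eqref{4.11}, \eqref{4.12}, and \eqref{4.14} show that
\[
F_{j-1}(\xi)={\rm Im}\big((\calA_j-1)e^{i\xi^-/h}\big)+o(1).
\]
By \eqref{4.6}, on any interval of $\xi$ of length $2\pi h$, the difference $\xi^--\xi$ is constant up to $o(h)$. Whatever this constant is, the average of $e^{-i\kappa F_{j-1}}$ over the interval equals $\calJ_0(\kappa|1-\calA_j|)+o(1)$. Since $h\ll d_{j-1}$, the second claim follows.
\end{proof}

We can now finish the proof of Theorem \ref{T2}. Fix $j_0$ so large that all the $o(1)$ terms above are small, independently of $N$. If $|\calA_j|\le\frac12$, then Lemma \ref{L5} and the choice of $\kappa$ give $|\calA_{j-1}|\le\frac14+o(1)\le\frac12$. Since $\calA_N=0$, we obtain $|\calA_{j_0+1}|\le\frac12$.

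Consider $U_2^B-U_2^A$ at time $s_{j_0+1}$ on the segment where $y=h_{j_0}$ and $|\tx-c_{j_0}|\le d_{j_0}$. By \eqref{4.14}, the contribution of packet $j_0+1$ is at least $(\frac12-o(1))V_{j_0}$ at some point. That of packet $j_0$ is $o(V_{j_0})$ by \eqref{4.8} and Lemma \ref{L4}. That of the remaining packets is $o(V_{j_0})$ by \eqref{4.1} and \eqref{4.3}. Hence for every $N>j_0$,
\beq\label{4.15}
\sup_{t\le1,\ y\le1}|U^A-U^B|\ge\tfrac14V_{j_0}.
\eeq

Let $N\to\infty$ along a subsequence for which both $\omega^A$ and $\omega^B$ converge. The limits are solutions, and they differ by \eqref{4.15}. We have $|\omega^A-\omega^B|\le\lambda_N\to0$ at the times $s_N\to0$, so equicontinuity in time shows that the limits have the same initial condition $\omega_0$. It satisfies $|\omega_0-1|\le\sum_{j\ge j_0}h_j^{\sigma/2}1_{E_j}$, and it is not constant near $\partial\Omega$ by Theorem A. This gives the remaining claims of Theorem \ref{T2}, with $\gamma=\frac\sigma2$.

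\section{Proof of Lemma \ref{L2}}\label{S5}

Fix a real $\varphi\in C_0^\infty(-1,1)$ with $\int\varphi^2=2e^2$. Let $\eps_j:=h_j^{\alpha+\sigma/2}$, so that $\eps_j^2\ell_j=S_jh_j$. Define
\[
\phi_j(x):=\eps_j\,\varphi\Big(\frac{x-x_j}{\ell_j}\Big)\cos\frac x{h_j}
\]
on $(-\pi,\pi]$, extend it periodically, and let $b_j(x,y):=\sum_n\hat\phi_j(n)e^{inx-|n|y}$ be its harmonic extension. We regard $b:=\sum_{j\ge j_0}b_j$ also as a harmonic function of $Z=e^{iz}\in\bbD$, with conjugate $\tilde b$ vanishing at $0$. Let $\calS$ be a primitive of $e^{(b+i\tilde b)/2}$, so that $\mu=e^{b-2y}$.

We have $\|\phi_j\|_{C^\alpha}\le Ch_j^{\sigma/2}$, and conjugation is bounded on $C^\alpha$ by Privalov's theorem. Hence $\|\calS'-1\|_{C^\alpha(\bar\bbD)}=o(1)$, and in particular $\calS$ is bi-Lipschitz. It is smooth on $\bar\bbD\setminus\{1\}$ because $\sum_j\phi_j$ is smooth away from $0$.

Points outside $Q_j$ are at distance at least $\frac12h_{j-1}$ from $\supp\phi_j\times\{0\}$, and $\ell_j\ge h_{j-1}$. At such points, each integration by parts against $\cos(x/h_j)$ in the Poisson integral gains a factor $Ch_j/h_{j-1}$, which is a fixed positive power of $h_j$. So $|b_j|+|\nabla b_j|\le Ch_j^2$ there. Since also $b_j(x,0)=0$ for $|x-x_j|\ge\ell_j$, we get
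\beq\label{5.1}
|b_j|\le Ch_jy\qquad\text{and}\qquad|\nabla b_j|\le Ch_j\qquad\text{on }(\bbT\times[0,1])\setminus Q_j .
\eeq
The box $Q_j$ is wider than it is tall, so any two points of this set are joined within it by a path of length at most $C$ times their distance. Thus $b_j$ is $Ch_j$-Lipschitz there, and summing in $j$ proves (a).

For each $k$ we have $|\hat\phi_j(n)|\le C_k\eps_j\ell_j\big(1+\ell_j\big||n|-h_j^{-1}\big|\big)^{-k}$. Since $h_j/\ell_j$ is a positive power of $h_j$, it follows that for any interval $I$ of length at most $2\pi$,
\beq\label{5.2}
|b_j|\le C\eps_j,\qquad|\nabla b_j|\le\frac{C\eps_j}{h_j},\qquad\Big|\int_Ib_j\,dx\Big|\le C\eps_jh_j,\qquad\Big|\int_I\partial_yb_j\,dx\Big|\le C\eps_j .
\eeq
Now let
\[
\tau_j(x,y):=x+\int_{x_j-4\ell_j}^x\big(e^{b_j(x',y)}-1\big)dx'\qquad\text{and}\qquad\Theta_j(y):=\int_\bbT\big(e^{b_j(x',y)}-1\big)dx' .
\]
The rectangle in (b) meets no $Q_i$ with $i\ne j$. So \eqref{5.1} gives $\partial_x\tau_j=e^{b_j}=\mu+O(h_j)$, as well as the two formulas for $\tau_j$ when $|x-x_j|>2\ell_j$. Expanding the exponential and using \eqref{5.1} and \eqref{5.2}, we find
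\[
|\tau_j-x|+|\Theta_j|\le C(\eps_jh_j+\eps_j^2\ell_j)\le CS_jh_j\qquad\text{and}\qquad|\partial_y\tau_j|\le C\Big(\eps_j+\frac{\eps_j^2\ell_j}{h_j}\Big)\le CS_j .
\]

Finally, $\int_\bbT\partial_yb_j\,dx=0$, so
\[
\Theta_j'(y)=\int_\bbT b_j\,\partial_yb_j\,dx+O(\eps_jS_j)=-2\pi\sum_n|n|\,|\hat\phi_j(n)|^2e^{-2|n|y}+o(S_j).
\]
By the decay of $\hat\phi_j$, the terms with $\big||n|h_j-1\big|>\frac1j$ contribute $o(S_j)$. We also have
\[
2\pi\sum_n|\hat\phi_j(n)|^2=\int_\bbT\phi_j^2\,dx=(1+o(1))e^2\eps_j^2\ell_j=(1+o(1))e^2S_jh_j .
\]
Hence $\Theta_j'(y)=-(1+o(1))S_je^{2-2y/h_j}$ for $y\in[\frac23h_j,2h_j]$, which completes the proof of (b).

\end{document}
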